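# Extra Servers Do Not Remove the Logarithm!

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the $(h,k)$-server problem, an online algorithm with $k$ servers competes against an offline algorithm with $h\le k$ servers. For paging, $k=2h$ makes the competitive ratio constant. For general metrics, the best lower bound with extra servers was $\Omega(\log\log h)$. We show that the truth is exponentially larger, however many servers the algorithm has. Our results, all for randomized algorithms, are the following.

1. There is a normed space in which the competitive ratio is $\Omega(\log h/(\log\log h)^6)$ for every $k$, including $k=\infty$.
2. On the real line, the ratio is $\Omega(\sqrt{\log h}/(\log\log h)^4)$ for every $k$.
3. For fixed $\varepsilon>0$ and $k\ge(1+\varepsilon)h$, the ratio is $O(\sqrt{\log n})$ in every $n$-point ultrametric. This is tight up to a power of $\log\log n$.
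4. For fixed $\varepsilon>0$ and $k\ge(1+\varepsilon)h$, the ratio is $O(\log^{3/2}h)$ in every metric space. Extra servers therefore do overcome the $\Omega(\log^2h)$ lower bound that holds for $k=h$.

> *Many hands make light work.*
> — English proverb

## 1 Introduction

The oldest remedy for a large competitive ratio is to give the algorithm more resources than its adversary. Sleator and Tarjan [ST85] showed that a cache of size $k$ can be $k/(k-h+1)$-competitive against a cache of size $h$. The $(h,k)$-server problem [MMS90], also called the $k$-server problem against weak adversaries [Kou99], asks how much of this survives in other metrics.

A constant ratio is still possible on weighted stars [You94] and on trees of bounded depth [BEJK17]. For thirty years, only constant lower bounds were known when $k\gg h$, and likewise for the infinite server problem [CKL17], where $k=\infty$. Bienkowski, Byrka, Coester and Jeż [BBCJ20] then proved a lower bound of $\Omega(\log\log h)$ for all $k$.

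Meanwhile the case $k=h$ was settled. Bubeck, Coester and Rabani [BCR23] refuted the randomized $k$-server conjecture with a lower bound of $\Omega(\log^2h)$, and a recent preprint [OAI26] gives the matching upper bound. The instances of [BCR23] have $h+1$ points, so one extra server makes them trivial. With twice the servers, the ratio could have been anywhere between $\log\log h$ and $\log^2h$.

We show that it lies between $(\log h)^{1-o(1)}$ and $O(\log^{3/2}h)$. Polylogarithmic hardness is thus a robust feature of the server problem, and does not depend on being short of one server. We do not close the gap between the exponents $1$ and $3/2$, and we make no claim about running times.

**Overview of the lower bound proof.** We request large groups of servers. A group is split into two sides, each side is split again, and so on for $D\approx\log h$ levels. At each level, $m$ fair coins decide which side is called next. The called side's share of the demand rises by a tiny amount $\eta$.

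At a requested point, the latest coins of all levels point the same way. Their effects add up to a large factor, so an online algorithm has to react to individual coins. An offline algorithm can instead fix each split at its final value. Its errors are sums of *future* coins, which have mean zero even at a requested point. These errors add up in squares, and a constant factor of spare servers absorbs them.

On the line, the offline algorithm pays for about $\sqrt m$ adjustments where the online algorithm pays for $m$. To do better, we let the two sides start at one point, where splitting is free, and then drift apart and back together. Each level gets its own coordinate of $\ell_\infty^D$, so that one unit of movement serves all levels at once. The ratio becomes $m$, and $m$ can be almost as large as $D$.

**Sources of the techniques.** The recursive three-stage schedule, with a random middle stage on two separated branches, comes from [BCR23]. There a single hole chooses a branch. The drifting shares and the offline plan are new here.

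The tree algorithm combines the generalized work function algorithm (see [Bur96]), quasiconvexity [KP95], and perturbed leaders [KV05]. The embedding of Section 6 uses the random partitions of [CKR01, FRT04], min-wise sampling [Bro97], and a rule resembling Harmonic [RS94]. Request-dependent tree embeddings appear in [BCLLM18], in [Lee18] (whose main claim was withdrawn), and in [OAI26]. The last of these also uses label strings and moving anchors. Its partitions depend on the posterior of an optimal solution under a known input distribution. Ours depend only on past requests.

**Organization.** Section 2 fixes the model. Section 3 gives the hard sequence and the bounds for the line and for ultrametrics. Section 4 proves the main lower bound. Sections 5 and 6 prove the upper bounds.

## 2 Preliminaries

All servers start at an origin $o$ of a metric space $\mathcal M$ with metric $d$. For finite $k$, another start changes only additive constants. We write $\mathrm{opt}$ for the optimal offline cost with $h$ servers, $B(x,s)$ for a closed ball, and $a\lesssim b$ for $a=O(b)$ with an absolute constant.

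**Definition 1.** $C(\mathcal M,h,k)$ is the infimum of all $C$ for which some randomized online algorithm with $k$ servers has expected cost at most $C\cdot\mathrm{opt}+\mathrm{const}$ on every request sequence.

We may assume that algorithms are lazy. By the easy direction of Yao's principle, a lower bound follows from random inputs of arbitrarily large cost that are hard for all deterministic algorithms.

**Demands.** A *demand* is a multiset of at most $h$ points. A configuration serves it by containing it.

**Proposition 2 (folklore).** *Consider finitely many demand sequences of length $T$. Suppose every point they use has $h$ distinct points within distance $\gamma$. Then they can be translated online into request sequences such that $\mathrm{opt}$ grows by at most $2h\gamma T$, and an online algorithm of cost $c$ for the requests yields one of cost at most $2c+2h\gamma T$ for the demands.*

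*Proof.* Replace each demand by a set of distinct nearby points, and request this set many times. If a lazy algorithm ever covers the whole set, a detour of cost $2h\gamma$ serves the demand. Otherwise it moves in every repetition, by at least a fixed positive distance. With enough repetitions, this costs more than sending $h$ servers to the demand and back. ∎

We always take $\gamma$ so small that its contribution is negligible. The offline problem for demands is a minimum-cost flow problem with integer constraints. So to bound $\mathrm{opt}$, it suffices to move a divisible mass of at most $h$.

## 3 Basic Construction and Analysis

**Theorem 3.** *For all $h\le k\le\infty$,*
$$C(\mathbb R,h,k)=\Omega\big(\sqrt{\log h}/(\log\log h)^4\big).$$
*For $k\le2h$, the same bound holds in an ultrametric with at most $h^{3/2}$ points.*

Let $h$ be large. Put $D=\lfloor\log_4(h/8)\rfloor$, $N=4^D$, $\ell=\ln D$, and
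$$L=\Big\lfloor\frac{D}{10^6\ell^3}\Big\rfloor,\quad m=\Big\lfloor\frac{L^2}{D}\Big\rfloor,\quad \nu=L+\frac{3m}2,\quad \eta=\frac{2\ell\nu}{Dm},\quad \mu=\nu+\eta m,\quad \Lambda=m\nu^D .$$
Then $m=\Theta(D/\ell^6)=o(L)$ and $\eta m=o(1)$. Since $\mu/\nu=1+2\ell/D$,
$$\Lambda\le m\mu^D/D\le\mu^D. \tag{1}$$

### 3.1 The hard sequence

**Rounds.** A *round* has two sides $b=\pm1$ and $q=2m+L$ steps.

- **Stage 1** has $m$ steps, in which both sides are active.
- **Stage 2** has $m$ steps. Each reveals a fair $\pm1$ coin, and only the side equal to the coin is active.
- **Stage 3** has $L$ steps, in which both sides are active.

Let $S(i)$ be the sum of the coins revealed up to and including step $i$. The *share* of side $b$ at step $i$ is
$$w(i,b)=\big(\tfrac12+\eta\,b\,S(i)\big)\cdot\mathbb 1[b\text{ is active at step }i].$$
Nonzero shares lie in $[\frac14,\frac34]$. A fixed side is active in $\nu$ steps in expectation. In Stage 2, the active side has expected share $\frac12+\eta$. Hence
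$$\mathbb E\sum_{i,b}w(i,b)=\mu .$$

**Phases.** A *phase* is a round of level $D$. For $j>1$, each step of a level-$j$ round contains an independent round of level $j-1$. The *times* of a phase are thus the tuples $t=(i_D,\dots,i_1)\in[q]^D$, in lexicographic order.

A *lineage* is a vector $b\in\{\pm1\}^D$. At time $t$, let $w_j=w(i_j,b_j)$, evaluated in the current level-$j$ round, and let $W(t,b)=\prod_jw_j$. The lineage is *active* if $W(t,b)>0$.

At time $t$ we demand $\lfloor NW(t,b)\rfloor$ servers at a point $x(t,b)$, for every active $b$. Demands at coinciding points are added. For active $b$ we have $NW(t,b)\ge1$. So the demands of a phase have expected total size at least $N\mu^D/2$.

The points $x(t,b)$ are chosen later. They depend only on the coins revealed by time $t$, and they satisfy the following condition within each phase.

> **(Sep)** If level $j$ is in Stage 2 at time $t$, and $t'<t$ and $b'_j\ne b_j$, then $d\big(x(t,b),x(t',b')\big)\ge m\nu^{j-1}$.

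### 3.2 The online cost

**Lemma 4.** *Play $P$ independent phases, at distance at least $\Lambda$ from one another and from the origin. Every online algorithm, with any number of servers, has expected cost at least $PmN\mu^D/4$. Without the distance assumption, the bound decreases by at most $Pk\Lambda$.*

*Proof.* Fix a phase. Let $U_t(b)$ be the expected number of times $t'\ge t$ of the phase at which $b$ is active, given the coins revealed by time $t$. Grouping later times by the highest level at which they differ from $t$ gives
$$U_t(b)=\sum_{j=0}^Dn_j\prod_{j'>j}\mathbb 1[b_{j'}\text{ is active at time }t].$$
Here $n_0=1$. For $j\ge1$, $n_j$ is $\nu^{j-1}$ times the expected number of later steps of the current level-$j$ round in which a given side is active. So $n_j\le\nu^j$, and $n_j$ does not depend on $b$.

At each time, assign to every active lineage the servers that meet its demand. Each server remembers its last lineage. Suppose a server remembering $b'$ is assigned to $b$ at time $t$. Call $U_t(b)-U_t(b')$ its *jump*. At a server's first assignment in the phase, the jump is $U_t(b)$.

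For a fixed lineage, $U_t(b)$ equals $\mathbb 1[b\text{ is active at }t]$ plus the conditional expectation of $U_{t+1}(b)$. By telescoping, the expected number of assignments is at most the expected sum of the jumps.

If $b'$ is active, the jump is zero. Otherwise let $j$ be its highest inactive level. The jump is $\sum_{i<j}n_i\le2\nu^{j-1}$. Level $j$ is in Stage 2 and $b'_j\ne b_j$, so by (Sep) the server has moved at least $m\nu^{j-1}$ since its last assignment.

A first jump is at most $2\nu^D=2\Lambda/m$. Under the distance assumption, it follows a movement of at least $\Lambda$. So every jump is at most $2/m$ times a movement, and these movements are disjoint. The first claim follows. Without the assumption, at most $k$ first jumps per phase are unpaid. ∎

### 3.3 The offline plan

A *task* of level $j\in\{0,\dots,D\}$ is a choice of a step and an active side at each level above $j$. Its *weight* is $\omega=\prod_{j'>j}w_{j'}$. The level-$D$ task is the whole phase, and a level-$0$ task is an active pair $(t,b)$.

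The plan hands each task a mass $8N\omega R$, where $R=1$ for the whole phase. A task of level $j\ge1$ divides its mass between its two sides in one of two ways.

- If $1/e\le R\le e$, it *anticipates*. Side $b$ holds the fraction $w(q,b)$ throughout the round. The subtask $(i,b)$ then has ratio $R\rho$, where $\rho=w(q,b)/w(i,b)$.
- Otherwise it *follows*. During step $i$, side $b$ holds the fraction $\frac12+\eta bS(i)$. Its subtasks have ratio $R$.

Since $|\rho-1|\le4\eta m\le\frac12$, we always have $\frac18\le R\le5$. Thus every level-$0$ task has enough mass for its demand.

To average over tasks, define a probability measure $Q$ as follows. Independently for each level, choose the coins of a round, a step $i$ and a side $b$, with probability $2^{-m}w(i,b)/\mu$. For every function $g$ of the data at the levels above $j$,
$$\mathbb E\sum_{\text{level-}j\text{ tasks}}\omega\,g=\mu^{D-j}\,\mathbb E_Q\,g. \tag{2}$$
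Let $\mathcal B$ be the event that some product $\rho_D\rho_{D-1}\cdots\rho_j$ lies outside $[1/e,e]$. A task follows only on $\mathcal B$.

**Lemma 5.** $Q(\mathcal B)\le2D^{-9}$.

*Proof.* Consider one level. In Stage 3 we have $\rho=1$. The other two stages together have $Q$-probability at most $2m/L$.

Condition on a step $i$ of those stages, on $b$, and on the coins revealed so far. The share $w(i,b)$ does not depend on the remaining coins, so they are still fair. Let $S'$ be their sum. Then $u=\rho-1=\eta bS'/w(i,b)$ is symmetric, and $|u|\le4\eta|S'|\le\frac12$.

Put $\lambda=10\ell$. For both signs,
$$\tfrac12\big((1+u)^{\pm\lambda}+(1-u)^{\pm\lambda}\big)\le(1-u^2)^{-\lambda}\cosh(\lambda u)\le e^{3\lambda^2u^2}.$$
A sum $S'$ of at most $m$ fair signs satisfies $\mathbb E\,e^{\theta S'^2}\le(1-2\theta m)^{-1/2}\le1+2\theta m$ whenever $\theta m\le\frac14$. Take $\theta=48\lambda^2\eta^2$, for which $\theta m=O(\ell^4/D)$. Using $\eta m\le4\ell L/D$, we get
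$$\mathbb E_Q\,\rho^{\pm\lambda}\le1+\frac{192\lambda^2(\eta m)^2}{L}\le1+\frac{\ell}{D}.$$
The levels are independent under $Q$. The maximal inequality for nonnegative supermartingales gives $Q(\mathcal B)\le2e^{\ell-\lambda}$. ∎

### 3.4 The metric space and conclusion

*Proof of Theorem 3.* On the line, put $x(t,b)=m\sum_jb_j\nu^{j-1}$, and translate phase number $p$ by $2p\Lambda$. Then (Sep) and the distance assumption of Lemma 4 hold.

At the start and end of a level-$j$ task, its mass is spread evenly over its $2^j$ points. Transferring mass between the sides costs $2m\nu^{j-1}$ per unit. An anticipating task transfers the fraction $\eta|S(q)|$ at its start and again at its end, and $\mathbb E|S(q)|\le\sqrt m$. A following task transfers at most $2\eta m$ in total.

By (2) and Lemma 5, the expected cost of a phase is at most a constant times
$$N\Lambda+N\sum_{j=1}^D\mu^{D-j}m\nu^{j-1}\big(\eta\sqrt m+\eta m\,Q(\mathcal B)\big)\lesssim N\mu^D\ell\sqrt m .$$
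Here we used (1) and $D\eta m/\nu=2\ell$. Comparing with Lemma 4 and letting $P\to\infty$ gives the ratio $\Omega(\sqrt m/\ell)=\Omega(\sqrt D/\ell^4)$.

For the ultrametric, put two lineages at distance $m\nu^{j-1}$ if $j$ is the highest level at which they differ. Replace each lineage by $h$ points at a tiny mutual distance, and play all phases in this one space. The offline bound is unchanged. By (1), the loss $k\Lambda$ in Lemma 4 is $o(mN\mu^D)$ when $k\le2h$. ∎

## 4 An Existential $(\log h)^{1-o(1)}$ Lower Bound

**Theorem 6.** *For all $h\le k\le\infty$, with $D=\Theta(\log h)$ as above,*
$$C(\ell_\infty^D,h,k)=\Omega\big(\log h/(\log\log h)^6\big).$$

We keep the demand sizes and the offline plan, and change only the points. The two sides of a round now start and end together. They are active for different numbers of steps, so they have to travel at slightly different speeds.

### 4.1 Construction

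Define the *pace* of side $b$ at step $i$ by
$$f(i,b)=\begin{cases}\mathbb 1[b\text{ is active at step }i]&\text{in Stages 1 and 2},\\ 1-bS(q)/(2L)&\text{in Stage 3}.\end{cases}$$
It is nonnegative and is known at step $i$. Side $b$ is active in $(m+bS(q))/2$ steps of Stage 2. So $\sum_if(i,b)=\nu$ for both sides, whatever the coins.

For an active pair $(t,b)$, write $f_j=f(i_j,b_j)$. Given $p_0\in[0,1]$, define for $j=1,\dots,D$
$$p_j=\nu^{j-1}\sum_{i<i_j}f(i,b_j)+f_j\,p_{j-1}\in[0,\nu^j],\qquad x_j=b_j\min\{p_j,\ \nu^j-p_j\}. \tag{3}$$
The paces in this formula are those of the current level-$j$ round. Let $x(t,b)$ be the point $(x_1,\dots,x_D)$ obtained from $p_0=0$.

We always have $b_jx_j\ge0$. In Stage 2 of level $j$ we have $m\nu^{j-1}\le p_j\le2m\nu^{j-1}$, so $b_jx_j\ge m\nu^{j-1}$. This proves (Sep). Translating phase number $p$ by $2p\Lambda$ along the first axis ensures the distance assumption of Lemma 4.

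### 4.2 Analysis

For $0\le j\le D$, put $F_j=\max_{j\le j'\le D}\prod_{j<i\le j'}f_i$. Note that $F_j\ge1$.

**Lemma 7.** $\mathbb E_QF_j^2\le4e$.

*Proof.* Under $Q$, the pace differs from $1$ only in Stage 3, where the two shares are $\frac12\pm\eta S(q)$. Hence
$$\mathbb E_Qf=1-\frac{\eta m}{\mu}\in[\tfrac12,1],\qquad \mathbb E_Q(f-1)^2\le\frac{m}{4L^2}.$$
So $\tilde f=f/\mathbb E_Qf$ is at least $f$, has mean $1$, and has second moment at most $1+m/L^2\le1+1/D$. Apply Doob's $L^2$ inequality to the products of the independent variables $\tilde f_i$. ∎

*Proof of Theorem 6.* Fix a task of level $j\ge1$. Let $X(b,p)$ be the point whose coordinates below $j$ vanish, and whose other coordinates are given by (3) with $b_j=b$ and $p_j=p$. Then $X(+,0)=X(-,0)$ and $X(+,\nu^j)=X(-,\nu^j)$. The task's mass starts at the first of these points and ends at the second.

Its subtask $(i,b)$ carries the mass of side $b$ from
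$$X\Big(b,\ \nu^{j-1}\sum_{i'<i}f(i',b)\Big)\quad\text{to}\quad X\Big(b,\ \nu^{j-1}\sum_{i'\le i}f(i',b)\Big).$$
Inactive steps have pace zero, so these pieces fit together. In particular, an anticipating task splits and rejoins its mass for free. Only two kinds of movement remain within a phase.

- A level-$0$ task serves its demand and then moves from $p_0=0$ to $p_0=1$. By (3), the distance is at most $F_0$.
- A following task of level $j$ makes $m$ transfers of the fraction $\eta$. Each is between points $X(+,p)$ and $X(-,p')$ with $p,p'\le2m\nu^{j-1}$. Their distance is at most $4m\nu^{j-1}F_j$.

By (2), the expected offline cost of a phase is at most a constant times
$$N\Lambda+N\mu^D\,\mathbb E_QF_0+N\sum_{j=1}^D\mu^{D-j}\,\eta m^2\nu^{j-1}\,\mathbb E_Q[F_j\mathbb 1_{\mathcal B}].$$
By (1), Cauchy–Schwarz, and Lemmas 5 and 7, this is
$$O\Big(N\mu^D\big(1+\ell m\sqrt{Q(\mathcal B)}\big)\Big)=O(N\mu^D).$$
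Lemma 4 now gives the ratio $\Omega(m)=\Omega(D/\ell^6)$. ∎

## 5 An $O(\sqrt{\log n})$ Upper Bound for Ultrametrics

From here on, letters from Sections 3 and 4 are reused with new meanings. Fix $\varepsilon\in(0,1]$ and $k\ge(1+\varepsilon)h$.

Let the *scales* be the numbers $\theta16^i$, $i\in\mathbb Z$, for some $\theta>0$. A *label* assigns a symbol to each scale, and at most $J$ of its symbols are not blank. The distance $d_T$ between two labels is the largest scale at which they differ. The origin has the all-blank label.

The restriction of a label to the scales $\ge s$ is a *node* $v$ of scale $s_v=s$. The node is *marked* if its symbol at $s$ is not blank. The nodes form a tree. The edge above $v$ has length $s_v$, and the resulting path metric dominates $d_T$.

**Lemma 8.** *For requests that are labels, some online algorithm with at most $(1+\varepsilon)h$ servers has expected cost $O(\varepsilon^{-3}\sqrt J)\cdot\mathrm{opt}_T$. Here $\mathrm{opt}_T$ is the $h$-server optimum under $d_T$.*

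**Theorem 9.** *Every $n$-point ultrametric $\mathcal U$ has $C(\mathcal U,h,k)=O(\varepsilon^{-3}\sqrt{\log n})$.*

*Proof.* Round distances to powers of $16$. In the resulting tree, give the children of each vertex distinct symbols, with the blank going to a child that has the most leaves. Every leaf gets a label with $J\le\log_2n$. Apply Lemma 8. ∎

The rest of this section proves Lemma 8. We first build a random $h$-server algorithm that serves each request with high probability, and then round it.

### 5.1 Prices

Index the requests by $1,2,\dots$, and add $h$ initial indices located at the origin. A *chain* is an initial index followed by an increasing sequence of requests. Request $t$ will receive a deterministic price $a_t\ge0$.

For a set $X$ of $h$ indices, consider $h$ disjoint chains within the first $t$ requests whose ends are $X$. Their cost is their total length plus the prices of the requests they omit. Let $W_t(X)$ be the least such cost. If $t\notin X$, then $W_t(X)=W_{t-1}(X)+a_t$. If $t\in X$, then $W_t(X)$ does not depend on $a_t$.

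**Claim 10.** *Let $t\notin X$ and $t\in Y$, with $W_{t-1}(X)$ and $W_t(Y)$ finite. Then some $y\in X\setminus Y$ satisfies*
$$W_t(X-y+t)+W_{t-1}(Y-t+y)\le W_{t-1}(X)+W_t(Y).$$

*Proof.* A system of chains is a bipartite matching. The right copy of each request is matched to the left copy of its predecessor, or to its own left copy if it is omitted. The unmatched left copies are the ends. In the union of optimal matchings for $X$ and $Y$, the alternating path from the right copy of $t$ ends at some $y\in X\setminus Y$. Exchange the two matchings along this path. ∎

Let $\delta=\varepsilon/6$ and $\kappa=c\delta/\sqrt J$, for a small constant $c$. Give the marked nodes independent variables $E_v\in[0,\frac14]$ with density $8\sin^2(4\pi x)$. Summing over the marked nodes of $y$, put
$$\xi_E(y)=\sum_vs_vE_v,\qquad \xi^*_E(y)=\sum_vs_v(E_v-\kappa).$$
Extend both additively to sets of indices. Define
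$$\Phi_t(E)=\min_X\,(W_t+\xi^*_E)(X),\qquad \Theta_t(E)=\min_{Y\ni t}\,(W_t+\xi^*_E)(Y)-\Phi_{t-1}(E).$$
The function $\xi_E^*$ is $1$-Lipschitz, so $\Theta_t\ge0$ and $\Phi_t\le2\,\mathrm{opt}_T$. Also $\Phi_0=0$ and $\Phi_t-\Phi_{t-1}=\min\{\Theta_t,a_t\}$.

Choose $a_t\ge0$ so that $\Pr[\Theta_t>a_t]\le\delta\le\Pr[\Theta_t\ge a_t]$. Taking expectations of the increments of $\Phi$ gives
$$\sum_ta_t\le2\,\mathrm{opt}_T/\delta. \tag{4}$$

### 5.2 An algorithm that may skip requests

Given $E$, let $u_t=W_t+\xi_E$, and let $X$ be the current configuration. At request $t$, move a server $y\in X$ to $t$ if
$$u_t(X-y+t)+\kappa\,d_T(y,t)\le u_{t-1}(X)+a_t.$$
If there is no such $y$, skip the request. Since $u\ge0$ and $u$ starts at zero, the total movement is at most $\sum_ta_t/\kappa$. By (4), this is $O(\varepsilon^{-2}\sqrt J)\,\mathrm{opt}_T$.

**Claim 11.** *Each request is skipped with probability at most $2\delta$.*

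*Proof.* Obtain $E'$ from $E$ by adding $2\kappa$ at the marked nodes of $t$. Let $g=\xi^*_{E'}-\xi_E$. For any $y$, the difference $g(t)-g(y)$ is $\kappa$ times the total scale of the marked nodes that belong to exactly one of $t$ and $y$. This is at least $\kappa\,d_T(y,t)$.

Apply Claim 10 to $X$ and to a set $Y$ attaining the minimum in $\Theta_t(E')$. It gives $y\in X$ with
$$u_t(X-y+t)-u_{t-1}(X)+g(t)-g(y)\le\Theta_t(E').$$
So the request is skipped only if $\Theta_t(E')>a_t$.

The square root of the density is Lipschitz on $\mathbb R$. Shifting one variable by $2\kappa$ therefore has squared Hellinger distance $O(\kappa^2)$. At most $J$ independent variables are shifted. Hence the laws of $E$ and $E'$ have total variation distance $O(\kappa\sqrt J)\le\delta$. ∎

### 5.3 Rounding

Let $y_t(v)$ be the expected number of this algorithm's servers below node $v$ at time $t$. Then $\sum_{t,v}s_v|y_t(v)-y_{t-1}(v)|$ is at most a constant times its expected movement.

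Draw $\lambda$ once, uniformly from $[1+\varepsilon/2,1+\varepsilon]$. Keep $\lfloor\lambda y_t(v)\rfloor$ virtual servers in the subtree of each node $v$, parking servers at inner nodes where needed. This is consistent because the floor is superadditive, and it uses $\lfloor\lambda h\rfloor$ servers. Every request is served, since $\lambda(1-2\delta)\ge1$.

The function $y\mapsto\mathbb E\lfloor\lambda y\rfloor$ vanishes for $y<\frac12$. Elsewhere its derivative is at most $\frac2\varepsilon\big(\frac{\varepsilon y}2+1\big)\frac2y=O(1/\varepsilon)$. So rounding multiplies the expected movement by $O(1/\varepsilon)$. Real servers follow the virtual ones lazily. This proves Lemma 8. ∎

## 6 A Universal $O(\log^{3/2}h)$ Upper Bound

**Lemma 12.** *For every metric space and every $h\ge2$, there is a randomized online rule that labels the requests, with $J=O(\log h)$, such that:*

1. $\mathbb E\,\mathrm{opt}_T\lesssim J\cdot\mathrm{opt}$.
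2. *The $d$-length of every chain is $O(\text{its }d_T\text{-length}+J\cdot\mathrm{opt}/h)$.*

Requests at the same point may receive different labels. We first draw the consequence.

**Theorem 13.** *Every metric space $\mathcal M$ has $C(\mathcal M,h,k)=O(\varepsilon^{-3}\log^{3/2}h)$ for $k\ge(1+\varepsilon)h$.*

*Proof.* Run the algorithm of Lemma 8 on the labels. Each of its at most $2h$ servers traces a chain. By Lemma 12, its expected true cost is $O(\varepsilon^{-3}\sqrt J\cdot J)\,\mathrm{opt}$. ∎

### 6.1 A measure that follows the requests

Let $\beta>0$ be a small absolute constant. Put $\mu_j=(4/5)^{J-j}$ and $\delta=\mu_1$. Choose $J=O(\log h)$ so that $h\delta^\beta$ is below a sufficiently small constant.

We maintain a finitely supported probability measure $z$, initially concentrated at $o$. Put
$$m(x,s)=\int\min\Big\{1,\frac{s^2}{d(x,u)^2}\Big\}\,dz(u),\qquad M=\delta+m,\qquad \rho(x,\mu)=\inf\{s:m(x,s)\ge\mu\},$$
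with $m(x,0)=z(\{x\})$. We freely use
$$M(x,\lambda s)\le\lambda^2M(x,s)\quad(\lambda\ge1),\qquad m(x,s)\le m(y,s+d(x,y)).$$
The second inequality shows that $\rho(\cdot,\mu)$ is $1$-Lipschitz. Hence the potential
$$\Psi(x)=\int_0^\infty\ln\frac{1+\delta}{M(x,s)}\,ds=\int_0^1\frac{\rho(x,\mu)}{\delta+\mu}\,d\mu$$
is $O(J)$-Lipschitz.

**The update.** Let $r$ be the request. If $z(\{r\})\ge\delta$, there is no update. Otherwise put
$$e(s)=\tau M(r,s)^{-\beta},\qquad f(s)=\min\{1,e(s)/s\},\qquad f(0)=1.$$
Inside integrals, write $b=d(r,u)$. Choose $\tau>0$ with $\int f(b)\,dz=\delta$, and move the fraction $f(b)$ of the mass at each $u$ to $r$. Primes denote values after the update. Each $M(x,s)$ changes by at most $\delta$, hence by at most a factor of $2$.

The function $f$ is nonincreasing, and $f(\lambda s)\ge f(s)/\lambda^2$ for $\lambda\ge1$. Therefore
$$f(s)\,m(r,s)\le I(s):=\int f(\max\{b,s\})\,dz\le\delta. \tag{5}$$
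Let $b_0$ solve $e(b_0)=b_0$. Then $f=1$ on $[0,b_0]$, and $M(r,b_0)\le2\delta$ by (5). Since $M(r,b)\ge\delta+z(B(r,b))$, we also have
$$\int_{b\le s}e(b)\,dz\le\tau\int_0^{m(r,s)}(\delta+\zeta)^{-\beta}d\zeta\le2e(s)\,m(r,s). \tag{6}$$

For a point $x$, write $a=d(x,r)$ and $m'(x,s)-m(x,s)=P_x(s)-N_x(s)$. Here $P_x$ collects the contributions of mass that moves closer to $x$, and $N_x$ those of mass that moves away. Define the *exposure* of $x$ to the update as
$$A(x)=e(a)+\int_0^\infty\frac{P_x(s)}{M(x,s)}\,ds .$$

Fix an optimal offline solution, whose server moves to $r$ just before each update.

**Lemma 14.** *We have $N_x(s)=0$ for $s\ge a$, and $N_x(s)\lesssim M(x,s)\,e(a)/a$ for $s<a$. The total exposure of the offline servers is $O(J)\,\mathrm{opt}$. So is $h\sum\tau$, where the sum is over all updates.*

*Proof.* For $s\ge a$, mass at $r$ counts fully in $m(x,s)$, so $N_x(s)=0$. Let $s<a$. Mass with $b\ge a/2$ contributes at most $f(a/2)\,m(x,s)$. For $b<a/2$, the integrand defining $m(x,s)$ drops by at most $16bs^2/a^3$. By (6), this mass contributes $O\big(s^2e(a)M(r,a)/a^3\big)$. Finally, $M(r,a)\le M(x,2a)\le4(a/s)^2M(x,s)$. This proves the first claim, with a constant independent of $\beta$.

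Now let $s\ge a$ and $\sigma=3s$. Then
$$P_x(s)\ge\tfrac34\int_{b>\sigma}f(b)\,dz. \tag{7}$$
For $\sigma\ge b_0$, this integral is at least $f(\sigma)\int_{b>\sigma}\sigma^2b^{-2}dz=\frac12e(\sigma)\,\partial_\sigma M(r,\sigma)$. Also $M(x,s)\le M(r,\sigma)$. Integrating over $\sigma\ge\max\{3a,b_0\}$ gives
$$\int\frac{P_x}{M}\,ds\ \ge\ \frac{e(\max\{3a,b_0\})-\tau}{8\beta}\ \ge\ \frac{e(a)/2-\tau}{8\beta}.$$
We have $\ln(M'/M)\ge P_x/(2M)-2N_x/M$ and $\int N_x/M\,ds\lesssim e(a)$. So for small $\beta$,
$$\Psi(x)-\Psi'(x)\ge A(x)/4-O(\tau).$$

The offline server at $r$ has exposure at least $\tau(2\delta)^{-\beta}$. By the choice of $\delta$, this absorbs all $h$ error terms. Thus the sum of $\Psi$ over the offline servers drops by at least an eighth of their total exposure. This sum starts at zero, is nonnegative, and rises by $O(J)$ per unit of offline movement. ∎

In particular,
$$\int_0^\infty|\ln M'(x,s)-\ln M(x,s)|\,ds\lesssim A(x). \tag{8}$$

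### 6.2 Remembering the recent past

Small clusters of $z$ can move quickly, so we draw cell centers from steadier measures. For each $s>0$, let $G_s$ start as the unit mass at $o$. At each update, remove the fraction $f(d(u,r)+2s)$ of its mass at each point $u$, and then add mass $I(s)$ at $r$.

**Lemma 15.** *For all $x$, and all $S\ge16s$,*
$$z(B(x,s/2))\le7\,G_s(B(x,s)),\qquad G_s(B(x,4s))\le1400\,G_S(B(x,S)).$$

*Proof.* Both are proved by induction on time.

For the first, let $\varphi(u)=\min\{1,(2-2d(x,u)/s)_+\}$. We show that $\int\varphi\,dz\le7G_s(B(x,s))$. If $a>s$, the left side loses at least the fraction $f(a+s)$, and the right side loses at most that fraction. If $a\le s$, the left side grows by at most $\int f(b)\min\{1,2b/s\}\,dz\le6I(s)$, by (5) and (6). Also $f(2s)\int\varphi\,dz\le I(s)$. Hence
$$\int\varphi\,dz'\le(1-f(2s))\int\varphi\,dz+7I(s)\le7G_s'(B(x,s)).$$

For the second, put $g=G_S(B(x,S))$. If $a>4s$, the left side loses at least the fraction $f(a+6s)$, and $g$ loses at most that fraction. If $a\le4s$, the left side loses at least the fraction $f(10s)$ and gains $I(s)$. Meanwhile $g$ loses at most the fraction $f(2S)$ and gains $I(S)$. If $S\le b_0$, then $I(S)=\delta\ge I(s)$, and we are done. Otherwise $f(2S)\le f(10s)/2$, and the claim follows from
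$$I(s)\le f(s)\,z(B(r,S/4))+16I(S)\le700f(10s)\,g+16I(S).\qquad∎$$

Letting $S\to\infty$ shows that $G_s(B(x,4s))\lesssim1$. Put
$$\gamma(x,s)=1+\ln\frac{\delta+G_s(B(x,4s))}{\delta+G_s(B(x,s))}.$$
By Lemma 15 these terms telescope. Over any set of $O(J)$ scales,
$$\sum_s\gamma(x,s)\lesssim J. \tag{9}$$

### 6.3 The labels

Draw $\log_{16}\theta$ uniformly from $[0,1]$, and $\lambda$ uniformly from $[2,3]$. Give an independent standard exponential variable $Y_u$ to the origin, to every requested point, and to a dummy symbol $\bot$.

**Cells.** Given $x$ and $s$, weight the points of $B(x,\lambda s)$ by $G_s$. Give $\bot$ the weight $(\delta/7-G_s(B(x,\lambda s)))_+$. The *cell* of $x$ at scale $s$ is the $u$ that minimizes $Y_u$ divided by its weight.

Two weight vectors $p,p'$ both select $u$ with probability at least $\min\{p_u,p'_u\}/\sum_v\max\{p_v,p'_v\}$. Therefore
$$\Pr[\text{the cells differ}]\le\|p-p'\|_1\Big/\sum_v\max\{p_v,p'_v\}. \tag{10}$$

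**Tags.** For $0\le j<J$, let $R_j(x)$ be the average of $\rho(x,\mu)$ over $\mu\in[\mu_j,\mu_{j+1}]$. Let $s_j(x)$ be the largest scale that is at most $R_j(x)/13$, or $0$ if $R_j(x)=0$.

A scale $s$ is *used* by $x$ if it equals some $s_j(x)$. In that case $x$ has the *tag* $(s,j,c)$, where $j$ is the least such index and $c$ is the cell of $x$ at scale $s$. Every point also has the root tag $(\infty,J,o)$.

After the update, $z(\{r\})\ge\delta$. So $R_0(r)=0$, and all tags of $r$ have $j\ge1$. By Lemma 15, they also have $c\ne\bot$.

**Hubs.** Each tag $(s,j,c)$ has an odometer, initially zero. If $c\ne\bot$, it also has a *hub*, initially at $c$. After the update, go through the tags of $r$. If the hub is farther than $8R_{j-1}(r)$ from $r$, move it to $r$ and add the distance to the odometer. A hub always stays within $3s$ of $c$.

**Labels.** At a used scale $s$, the label of $x$ consists of its tag and the integer $\lfloor\text{odometer}/s\rfloor$. At all other scales it is blank. A request keeps forever the label it has once the hubs have moved.

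**Lemma 16.** *For a tag $(s,j,c)$ with $j\ge1$ and hub $y$, let $H$ be the average of $\min\{\rho(y,\mu),2s\}$ over $\mu\in[\mu_{j-1},\mu_j]$. Moving the hub by $\Delta$ lowers $H$ by at least $\Delta/8$. With $a_y=d(y,r)$, an update raises $H$ by*
$$O\big(\min\{\tau\mu_j^{-\beta},\ s\,e(a_y)/a_y\}\big).$$

*Proof.* Suppose the hub moves from $y$ to $r$. Comparing integrands gives
$$m(r,\Delta/4)+m(y,\Delta/4)\le\tfrac54\,m(r,2\Delta).$$
Since $R_{j-1}(r)<\Delta/8$, we have $m(r,\Delta/4)\ge\mu_{j-1}$. Suppose the same held for $y$. Then $m(r,2\Delta)\ge\frac85\mu_{j-1}$. For the root, this exceeds $1$. For any other tag it exceeds $\mu_{j+1}$, so $R_j(r)\le2\Delta\le12s$, which is also impossible. Hence $H\ge\Delta/4$ before the move, and $H\le\Delta/8$ after it.

An update raises $H$ by at most $O(1/\mu_j)\int N_y(\sigma)\,d\sigma$. The integral is over those $\sigma<\min\{2s,a_y\}$ with $m(y,\sigma)\ge\mu_{j-1}$ and $m'(y,\sigma)\le\mu_j$. There $M(y,\sigma)\lesssim\mu_j$. By Lemma 14, the rise is $O(\min\{s,a_y\}\,e(a_y)/a_y)$. If any such $\sigma$ exists, then $M(r,2a_y)\ge\mu_{j-1}$, and so $e(a_y)\lesssim\tau\mu_j^{-\beta}$. ∎

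### 6.4 Proof of Lemma 12(2)

Consider consecutive elements of a chain, at label distance $S$. Let $(s,j,c)$ be their common tag of least scale above $S$, possibly the root. Both elements have $s_{j-1}\le S$, and hence $R_{j-1}\lesssim S$. So each was within $O(S)$ of this tag's hub at its own time. Their true distance is at most $O(S)$ plus the hub's movement in between.

Consider a maximal run of the chain whose labels share a nonblank symbol at scale $s$. That symbol's hub moves at most $s$ during the run. The run begins with a step of $d_T$-length at least $s$. Summing over the geometric sequence of scales bounds all such movement by a constant times the $d_T$-length of the chain.

For the root, $H$ starts at zero. By Lemmas 16 and 14, its hub moves $O(\sum\tau)=O(J\,\mathrm{opt}/h)$ in total. ∎

### 6.5 Proof of Lemma 12(1)

Track the current label of each offline server through its moves, the updates, and the hub movements. The total $d_T$-length of these label changes bounds $\mathrm{opt}_T$. We charge it to $O(J)$ per unit of offline movement and $O(1)$ per unit of exposure. Lemma 14 then completes the proof.

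**Changes of scale.** Suppose $R_j$ changes from $R$ to $R'$. The random shift $\theta$ makes $s_j$ change with probability at most $\min\{1,|\ln(R'/R)|\}$. The cost is at most $\max\{R,R'\}$, so its expectation is $O(|R-R'|)$. Summed over $j$, this is $O(J\Delta)$ for a move of length $\Delta$. For an update, it is at most a constant times
$$\int_0^1\frac{|\rho'(x,\mu)-\rho(x,\mu)|}{\delta+\mu}\,d\mu=\int_0^\infty|\ln M'(x,s)-\ln M(x,s)|\,ds\lesssim A(x).$$

**Changes of cell caused by a move.** Let $x$ move by $\Delta$. Scales below $\Delta$ cost $O(\Delta)$ in total. At a used scale $s\ge\Delta$, (10) bounds the probability of a change by a constant times
$$\ln\frac{\delta+G_s(B(x,\lambda s+\Delta))}{\delta+G_s(B(x,\lambda s-\Delta))}. \tag{11}$$
The average of (11) over $\lambda$ is $O(\gamma(x,s)\Delta/s)$. By (9), the expected cost is $O(J\Delta)$.

**Changes of cell caused by an update.** Put $g=\delta+G_s(B(x,\lambda s))$, and $i=I(s)/g$ if $a\le\lambda s$, with $i=0$ otherwise. Mass in this ball decays by at most the fraction $4f(a+s)$. By (10), the cell changes with probability $O(f(a+s)+i)$. To pay for $i$, we use
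$$\omega_s(x)=\Big(\ln\frac{M(x,s)}{14g}\Big)_+,\qquad \Omega(x)=\sum_ss\,\omega_s(x).$$

Call $s$ *relevant* for $x$ if it is used, or if $M(x,s)>14(\delta+G_s(B(x,s)))$. Only relevant scales contribute to $\Omega$. A used scale $s_j$ has $M(x,s_j)=\Theta(\mu_j)$. For a scale of the second kind, Lemma 15 gives
$$M(x,s/8)\le\delta+z(B(x,s/2))+m(x,s)/16\le\tfrac9{16}M(x,s).$$
So there are $O(1)$ relevant scales per doubling of $M(x,\cdot)$, and $O(J)$ in all.

This has two consequences. First, a move of length $\Delta$ raises $\mathbb E\,\Omega$ by $O(J\Delta)$. For $s<\Delta$, use $\omega_s\lesssim J$. For $s\ge\Delta$, the move changes $\ln M$ by at most $2\Delta/s$, and (11) and (9), applied at the destination, bound the change in $\ln g$.

Second, summing over the scales that are relevant before or after an update,
$$\sum_ss\,f(a+s)\lesssim e(a). \tag{12}$$
Indeed, the terms are at most $s\,e(a)/a$ for $s\le a$, and at most $e(s)$ for $s>a$. Both series are geometric.

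We claim that for an absolute constant $K$,
$$\frac i2\le\omega_s-\omega_s'+K\Big(f(a+s)+|\ln M'-\ln M|+\mathbb 1[a\le3s]\frac{I(s)}{M}\Big), \tag{13}$$
where $M=M(x,s)$. Note that $i\le1$. There are three cases.

- If $f(a+s)\ge\frac18$, then $M\lesssim\delta$ by (5). So $\omega_s'=O(1)$, and (13) holds.
- If $f(a+s)<\frac18$ and $\omega'_s>0$, use $\ln g'\ge\ln g-8f(a+s)+i/2$.
- If $\omega'_s=0$, then $M\le2M'\le28g'\le56g$, and the last term covers $i$.

For $a\le3s$, split $I(s)$ at $b=12s$ and apply (7) to the far part. This gives
$$s\,\frac{I(s)}{M(x,s)}\lesssim s\,f(a+s)+\int_{3s}^{4s}\frac{P_x(\sigma)}{M(x,\sigma)}\,d\sigma .$$
Multiply (13) by $s$, sum over the scales in (12), and average over $\theta$ using (8). The expected cost of the cell changes is at most a constant times $\mathbb E[\Omega(x)-\Omega'(x)]$, plus $O(A(x))$. Since $\Omega$ is nonnegative and starts at zero, the total is $O(J)\,\mathrm{opt}$.

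**Changes of the odometer reading.** Consider a maximal period in which an offline server keeps a tag $(s,j,c)$. By Lemma 16, the changes of $\lfloor\text{odometer}/s\rfloor$ cost $O(s)$ plus a constant times the rises of $H$ in that period. Charge the term $O(s)$ to the label change that began the period. These charges sum geometrically over $s$.

It remains to sum the rises of $H$ over the tags of $x$ in one update. Each hub is within $6s$ of $x$. Tags with $s\le a/12$ contribute $O(s\,e(a)/a)$ each. A tag with $s>a/12$ has $R_j(x)>a$, so $M(r,a)\lesssim\mu_j$, and it contributes $O(\tau\mu_j^{-\beta})$. The tags have distinct scales and distinct indices $j$. Both sums are therefore $O(e(a))$, and $e(a)\le A(x)$. ∎
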